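# The modified KdV limit of the Fermi–Pasta–Ulam–Tsingou chain in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that long waves in the β-FPUT chain, with either sign of β, converge to two counter-propagating solutions of the modified KdV equation. The data need only have finite energy. The convergence holds in the energy norm, on every bounded interval of macroscopic time. The same theorem gives the Gardner limit of the α+β chain. Compactness comes from a lattice version of Kato's local smoothing, following an idea that Holden, Koley and Risebro used for a difference scheme. To identify the limit, we prove that real distributional solutions of the focusing or defocusing mKdV and Gardner equations are unique in $L^\infty_tL^2_x$. In particular, mKdV has unconditional uniqueness in $H^s(\mathbb R)$ for all $s\ge 1/6$.

## 1. Introduction

The FPUT chain with strains $r_n$, momenta $p_n$ and time $\tau$ is

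$$\frac{dr_n}{d\tau}=p_{n+1}-p_n,\qquad \frac{dp_n}{d\tau}=V'(r_n)-V'(r_{n-1}),\qquad n\in\mathbb Z. \tag{1}$$

Small long waves formally obey

$$u_t+u_{xxx}+f(u)_x=0,\qquad f(u)=au^2+bu^3,\qquad (a,b)\in\mathbb R^2\setminus\{0\}. \tag{2}$$

This is KdV if $b=0$, mKdV if $a=0$, and the Gardner equation otherwise. It is focusing if $b>0$. The Hamiltonian of the chain controls only the $L^2$ norm of $u$, so $L^2$ is the natural space for the limit.

### 1.1 Previous results

**The lattice limit.** For $V'''(0)\ne0$, Schneider and Wayne [SW] justified the KdV limit for smooth data. Hong, Kwak and Yang [HKY] reached $H^s$, $s>3/4$, for short times, and asked about the energy space. Koch and Liu [KL2] answered their question: they treat $L^2$ data on arbitrary time intervals, with an error estimate in $H^{-1}$, and $s>-3/4$ for short times. Hong and Jang [HJ] obtain an $L^2$ error estimate for $s>0$.

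These results do not cover the β-model, where $V'''(0)=0$ and the limit is mKdV. The justifications I know in that case, by Khan–Pelinovsky [KP] and Norton–Wayne [NW], require data with several derivatives. There is also an obstruction to extending the perturbative methods of [KL2, HJ]. Unlike the KdV flow, the mKdV flow is not uniformly continuous on bounded subsets of $L^2$ [KPV, CCT].

**Uniqueness.** Weak $L^2$ solutions go back to Kato [Ka]. For KdV they are unique by Zhou [Zh]. The mKdV flow extends continuously to $H^s$, $s>-1/2$ [HGKV], but this does not give uniqueness of weak solutions. Unconditional uniqueness for mKdV is known for $s>1/4$ by Kwon, Oh and Yoon [KOY], improving [MPV].

For the defocusing sign more is known. Klaus, Koch and Liu [KKL] prove uniqueness for the Gardner equation in a class with local smoothing. Ouyang [Ou] proves uniqueness for mKdV among Green solutions in $C_tL^2_x$. That proof uses real Miura maps and does not apply to the focusing equation.

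### 1.2 New results

Let $J\ni0$ be a compact interval. A *weak solution* on $J$ is a real function $u\in L^\infty(J;L^2(\mathbb R))$ such that $f(u)\in L^1(J\times I)$ for every bounded interval $I$, and (2) holds in distributions. The condition on $f(u)$ serves only to give the equation a meaning. By (2), $u$ has a representative that is weakly continuous from $J$ to $L^2$, and we always use it.

**Theorem 1.** *Two weak solutions of (2) on $J$ with the same initial value coincide. For every real $u_0\in L^2(\mathbb R)$ the weak solution exists for all times, belongs to $C(\mathbb R;L^2)\cap L^2_{\rm loc}(\mathbb R;H^1_{\rm loc})$, and conserves the $L^2$ norm.*

Since $H^{1/6}\subset L^3$, mKdV of either sign has unconditional uniqueness in $L^\infty_tH^s_x$ for $s\ge1/6$. This is the whole range of $s$ for which $u^3$ is locally integrable for every $u\in H^s$.

We turn to the chain. After dividing $(r,p)$ by an amplitude, we consider (1) with

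$$V'(s)=s+\frac{\varepsilon^2}{12}f_\varepsilon(s),\qquad |f_\varepsilon(s)|\le\Lambda(s^2+|s|^3),\qquad f_\varepsilon\to f\ \text{ locally uniformly as }\varepsilon\to0, \tag{3}$$

where each $f_\varepsilon$ is locally Lipschitz. This includes the following models with $C^2$ potentials.

| Model | Physical force | Amplitude | $f(s)$ |
|---|---|---|---|
| β | $r+\beta r^3+o(r^3)$ | $\varepsilon$ | $12\beta s^3$ |
| α+β | $r+\varepsilon\alpha r^2+\beta r^3$ | $\varepsilon$ | $12\alpha s^2+12\beta s^3$ |
| α | $r+\alpha r^2+o(r^2)$ | $\varepsilon^2$ | $12\alpha s^2$ |

In the first and third rows we modify the potential away from $0$ to obtain the bound in (3). This has no effect, because by (7) below the physical strains tend to zero uniformly.

For a sequence $c$, let $[c]_\varepsilon$ be the step function equal to $c_n$ on $[\varepsilon n,\varepsilon(n+1))$. Define the right- and left-moving profiles by

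$$u^\pm_\varepsilon(\pm t,\,x\mp\varepsilon\tau)=\tfrac12\,[\,r(\tau)\mp p(\tau)\,]_\varepsilon(x),\qquad t=\varepsilon^3\tau/24 .$$

**Theorem 2.** *Assume (3), and suppose $\|u_\varepsilon^+(0)\|_2^2+\|u_\varepsilon^-(0)\|_2^2\le M^2$. For small $\varepsilon$, the $\ell^2$ solution of (1) is global. Moreover, for every $T>0$:*

1. *If $u^+_\varepsilon(0)\rightharpoonup u_0^+$ weakly in $L^2$, then $u^+_\varepsilon(t)\rightharpoonup u^+(t)$ weakly in $L^2$, uniformly for $|t|\le T$. Here $u^+$ is the weak solution of (2) with initial value $u_0^+$. The same holds with $-$ in place of $+$.*
2. *If $u^\pm_\varepsilon(0)\to u_0^\pm$ strongly in $L^2$ for both signs, then*
$$\sup_{|t|\le T}\|u_\varepsilon^\pm(t)-u^\pm(t)\|_{L^2(\mathbb R)}\to0 .$$

For the β-model in physical variables, part 2 gives

$$\sup_{|\tau|\le T\varepsilon^{-3}}\big\|\varepsilon^{-1}[r(\tau)]_\varepsilon-u^+(t,\cdot-\varepsilon\tau)-u^-(-t,\cdot+\varepsilon\tau)\big\|_{L^2}\to0,$$

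where $u^\pm$ are arbitrary $L^2$ solutions of $u_t+u_{xxx}+12\beta(u^3)_x=0$. Part 1 requires no preparation of the data. For example, a fixed fraction of the energy may sit at lattice-scale wavelengths without affecting the long wave.

The new content of both theorems is the case $b\ne0$. The proof gives no rate of convergence.

### 1.3 Method and credit

Holden, Koley and Risebro [HKR] proved convergence of a KdV difference scheme for $L^2$ data. They reproduced Kato's weighted $L^2$ estimate on the grid and then applied Aubin–Simon compactness. Section 2 applies this idea to the energy density of the chain, with a weight moving at the speed of sound. Moving weighted energies for FPUT appear in Mizumachi's work on soliton stability [Mi]. Interleaved variables are used in [KL1], and a compactness–uniqueness strategy for a lattice limit in [KOVW].

Section 3 proves uniqueness without estimating the difference of two solutions. We show that the Lax pair of [AKNS] can be solved for any weak solution, and that its fundamental matrix is entire of order at most three in the spectral parameter. For two solutions with the same data, the quotient of these matrices tends to the identity along every non-imaginary ray. The Phragmén–Lindelöf principle finishes the proof.

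This last step is modelled on proofs of the Borg–Marchenko theorem such as [Be]. Equation (14) below is a classical squared-eigenfunction identity, of the kind used to define Green solutions in [FKV, Ou].

Sections 2 and 3 are independent and have separate notation.

## 2. Local smoothing and compactness on the lattice

We work under the hypotheses of Theorem 2. Constants may depend on $M$ and $\Lambda$, but not on $\varepsilon$.

### 2.1 Energy

Put $h=\varepsilon/2$, $z_{2n}=r_n$, $z_{2n-1}=-p_n$ and $F_\varepsilon(s)=\int_0^sf_\varepsilon$. Define

$$y_m=z_m+\frac{h^2}{3}\mathbf 1_{m\text{ even}}\,f_\varepsilon(z_m),\qquad e_m=\frac{z_m^2}{2}+\frac{h^2}{3}\mathbf 1_{m\text{ even}}\,F_\varepsilon(z_m).$$

In the time $t=h^3\tau/3$, the chain and its local energy law read

$$\dot z_m=-\frac3{h^3}(y_{m+1}-y_{m-1}),\qquad \dot e_m=y_m\dot z_m=-\frac3{h^3}(y_my_{m+1}-y_{m-1}y_m). \tag{4}$$

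Also

$$\|z(t)\|^2:=h\sum_m z_m(t)^2=\|u_\varepsilon^+(t)\|_2^2+\|u_\varepsilon^-(-t)\|_2^2 . \tag{5}$$

The system is a locally Lipschitz ODE in $\ell^2$. As long as $\|z\|\le2M$, we have $|z_m|\le2Mh^{-1/2}$, and therefore

$$h^2|f_\varepsilon(z_m)|\le Ch|z_m|,\qquad y_m=(1+O(h))z_m,\qquad 2e_m=(1+O(h))z_m^2 . \tag{6}$$

The sum $\sum e_m$ is conserved. By a continuity argument, for small $h$ the solution is global, (6) always holds, and

$$\|z(t)\|^2=(1+O(h))\|z(0)\|^2\quad\text{uniformly in }t\in\mathbb R. \tag{7}$$

### 2.2 Local smoothing

Let $x_m=x_m(t)=hm-6t/h^2$ be the position of site $m$ in the right-moving frame. Write $Dy_m=(y_{m+1}-y_m)/h$.

**Lemma 3.** *For every bounded interval $I$ and every $T>0$,*
$$\int_{-T}^T h\sum_{x_m(t)\in I}(Dy_m)^2\,dt\le C_I(1+T).$$

*Proof.* Let $\rho=\operatorname{sech}$ and $\varphi(x)=\int_{-\infty}^x\rho$. Put $\rho_m=\rho(x_m)$, $\varphi_m=\varphi(x_m)$ and $\omega_m=(\varphi_{m+1}-\varphi_m)/h$. Since $|\rho'|,|\rho''|\le\rho$,

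$$\omega_m=(1+O(h))\rho_m,\qquad \tfrac12(\omega_m+\omega_{m-1})=(1+O(h^2))\rho_m .$$

By (4) and summation by parts,

$$\frac d{dt}\,h\sum\varphi_me_m=\frac3{h^2}\,h\sum\big(\omega_my_my_{m+1}-2\rho_me_m\big).$$

Insert $2y_my_{m+1}=y_m^2+y_{m+1}^2-h^2(Dy_m)^2$, and set $\mathcal D=h\sum\omega_m(Dy_m)^2$. This gives

$$\frac d{dt}\,h\sum\varphi_me_m+\frac32\mathcal D=\frac3{h^2}\,h\sum\Big(\frac{\omega_m+\omega_{m-1}}2\,y_m^2-2\rho_me_m\Big). \tag{8}$$

For odd $m$ we have $y_m^2=2e_m$. For even $m$, (3) and (6) give

$$y_m^2-2e_m=\frac{2h^2}3\big(z_mf_\varepsilon(z_m)-F_\varepsilon(z_m)\big)+\frac{h^4}9f_\varepsilon(z_m)^2=O\big(h^2(y_m^2+y_m^4)\big).$$

So the singular factor $h^{-2}$ cancels, and the right side of (8) is at most

$$Ch\sum\rho_m(y_m^2+y_m^4)\le C\big(1+\sup_m\rho_my_m^2\big).$$

By telescoping and Cauchy–Schwarz,

$$\sup_m\rho_my_m^2\le\sum|\rho_{m+1}-\rho_m|\,y_{m+1}^2+h\sum\rho_m|Dy_m|\,|y_m+y_{m+1}|\le C\big(1+\mathcal D^{1/2}\big).$$

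Hence $\frac d{dt}h\sum\varphi_me_m+\mathcal D\le C$. Since $0\le h\sum\varphi_me_m\le C$, integration in time proves the lemma. ∎

### 2.3 Compactness

**Proposition 4.** *Every sequence $\varepsilon\to0$ has a subsequence along which $u^+_\varepsilon(t)\rightharpoonup u(t)$ weakly in $L^2$, locally uniformly in $t\in\mathbb R$. The limit lies in $L^2_{\rm loc}(\mathbb R;H^1_{\rm loc})$ and is a weak solution of (2) on every compact time interval.*

*Proof.* Let $Y_h(t,\cdot)$ be the piecewise linear function with value $y_m(t)$ at $x_m(t)$. By (7) and Lemma 3, it is bounded in $L^\infty_tL^2_x$ and in $L^2(-T,T;H^1(I))$, for all $T$ and all bounded $I$.

For $\eta\in C_c^\infty(I)$, let $\ell_h(t)=h\sum\eta(x_m)z_m$. On $[x_{2n},x_{2n+2})$ the function $u_\varepsilon^+(t)$ equals $(z_{2n}+z_{2n-1})/2$. Thus, uniformly in $t$,

$$\ell_h(t)=\int u^+_\varepsilon(t)\,\eta\,dx+O_\eta(h)=\int Y_h(t)\,\eta\,dx+O_\eta(h).$$

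By (4), summation by parts and Taylor's formula,

$$\begin{aligned}\dot\ell_h&=-\frac6{h^2}\,h\sum\eta'(x_m)z_m+\frac3{h^3}\,h\sum\big(\eta(x_{m+1})-\eta(x_{m-1})\big)y_m\\&=h\sum\eta'''(x_m)y_m+2h\sum_{m\text{ even}}\eta'(x_m)f_\varepsilon(z_m)+O_\eta(h^2).\end{aligned} \tag{9}$$

Each term in the last line is bounded by $C_\eta(1+\|Y_h(t)\|_{L^\infty(I)})$, which is bounded in $L^2(-T,T)$. The functions $\ell_h$ are therefore equicontinuous.

Apply Arzelà–Ascoli and a diagonal argument over a countable set of $\eta$ that is dense in $L^2$. Along a subsequence, $u_\varepsilon^+(t)$ and $Y_h(t)$ converge weakly, locally uniformly in $t$, to a bounded weakly continuous $u:\mathbb R\to L^2$. By lower semicontinuity, $u\in L^2_{\rm loc}H^1_{\rm loc}$. In particular $u\in L^3_{\rm loc}(\mathbb R^2)$.

The embedding $H^1(I)\subset C(\bar I)$ is compact, so for every $\vartheta>0$,

$$\|Y_h-u\|_{C(\bar I)}\le\vartheta\|Y_h-u\|_{H^1(I)}+C_\vartheta\|Y_h-u\|_{H^{-1}(I)} .$$

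The last norm is bounded and tends to zero for each $t$. It follows that $Y_h\to u$ in $L^2(-T,T;C(\bar I))$.

Along a further subsequence, $Y_h(t)\to u(t)$ uniformly on $I$ for almost every $t$. For these $t$, (3) and (6) show that the Riemann sum over even $m$ in (9) converges to $\int\eta'f(u)\,dx$. These sums are bounded in $L^2(-T,T)$, so they also converge in $L^1(-T,T)$. The limit of (9) is

$$\frac d{dt}\int u\eta\,dx=\int\big(u\eta'''+f(u)\eta'\big)dx,$$

which is (2). ∎

## 3. Uniqueness of weak solutions

Let $u$ be a weak solution on $J$ with $\|u(t)\|_2\le M$. Put

$$A=-a/3,\qquad B=-b/2,\qquad v=A+Bu,\qquad g(u)=3Au^2+2Bu^3,$$

so that $u_t+u_{xxx}=g(u)_x$.

Fix $\chi_0\in C_c^\infty(\mathbb R)$ with integral one. Let $w(t,\cdot)$ be the primitive of $u(t,\cdot)$ normalized by

$$\int\chi_0\,w(t)\,dx=\int_0^t\!\!\int\big(\chi_0\,g(u)-\chi_0''u\big)\,dx\,dt'.$$

Weak continuity of $u$ and the $L^2$ bound make $w$ continuous on $J\times\mathbb R$. The distribution $w_t+u_{xx}-g(u)$ is independent of $x$ and pairs to zero with $\chi_0$. Hence

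$$w_x=u,\qquad w_t+u_{xx}=g(u). \tag{10}$$

**Calculus at this regularity.** Let $\mathcal X$ be the algebra of continuous functions on $J\times\mathbb R$ that lie in $L^\infty(J;H^1(I))$ for every bounded $I$. Let $\mathcal Y$ be the space of distributions that lie in $L^\infty(J;H^{-1}(I))$ for every bounded $I$. Then $u_x,u^2\in\mathcal Y$. Multiplication $H^1(I)\times H^{-1}(I)\to H^{-1}(I)$ is continuous, so $\mathcal Y$ is an $\mathcal X$-module.

Suppose a vector function $F\in\mathcal X$ has $F_t\in\mathcal Y$, and $\Theta$ is smooth near its range. Then $\Theta(F)_t=\Theta'(F)F_t$. To see this, mollify in $x$. The mollifications of $F$ converge locally uniformly. For almost every $t$, those of $F(t)$ and $F_t(t)$ converge in $H^1(I)$ and $H^{-1}(I)$ respectively, with uniform bounds. Dominated convergence gives the chain rule, which we use freely below.

### 3.1 The Lax pair

For $k\in\mathbb C$, set

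$$U_0=\begin{pmatrix}k&0\\A&-k\end{pmatrix},\qquad \sigma=\begin{pmatrix}0&1\\B&0\end{pmatrix},\qquad S=S(w)=e^{-w\sigma}U_0e^{w\sigma},$$

$$R=(2uv-4k^2)S-(Au^2+4k^2u)\sigma-u_xS' .$$

Primes on $S$ denote derivatives in $w$. This is the AKNS pair after a gauge change that removes $u_{xx}$ and $u^3$. Note that $S\in\mathcal X$ and $R\in\mathcal Y$.

We have $S^2=k^2$, $\sigma^2=B$ and $S\sigma+\sigma S=A$, as multiples of the identity. Consequently

$$S'=[S,\sigma],\qquad S''=4BS-2A\sigma,\qquad [S,S']=4k^2\sigma-2AS .$$

For any function $w$ that is smooth in $x$, with $u=w_x$, these relations give

$$\begin{aligned}R_x&=u_x(2AS-4k^2\sigma)+\big((2uv-4k^2)u-u_{xx}\big)S',\\ [S,R]&=u_x(2AS-4k^2\sigma)-(Au^2+4k^2u)S'.\end{aligned}$$

Since $2u^2v+Au^2=g(u)$, if $w$ is also absolutely continuous in $t$ we obtain

$$S_t-R_x+[S,R]=\big(w_t+u_{xx}-g(u)\big)S' . \tag{11}$$

Return to the weak solution. A *Lax solution* is a vector or matrix function $\phi\in\mathcal X$ satisfying $\phi_x=S\phi$ and $\phi_t=R\phi$.

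**Lemma 5.** *For each $k$ there is an invertible matrix Lax solution $\Phi$ with $\Phi(0,0)=\mathrm{Id}$. Every Lax solution $\phi$ equals $\Phi\,\phi(0,0)$. For fixed $(t,x)$, the matrices $\Phi^{\pm1}$ are entire in $k$ and satisfy*
$$|\Phi(t,x;k)^{\pm1}|\le\exp\big(C_x(1+|k|)^3\big).$$

*Proof.* The matrix $R$ need not have a value at a fixed $x$. We therefore average over an interval of length about $1/|k|$.

Let $\rho\ge1$ and $|k|<\rho$. Let $w^\delta$ be the standard mollification of $w$ in $x$, with $0<\delta\le1$. There is $C_0\ge1$ such that $|S|,|S'|,|S''|\le C_0\rho$ on $J\times[0,1]$, both for $w$ and for every $w^\delta$. Put $l=1/(4C_0\rho)$. Choose $0\le\chi\in C_c^\infty(0,l)$ with $\int\chi=1$, $\chi\le C\rho$ and $|\chi'|\le C\rho^2$.

Solve $\partial_xN_0=SN_0$ with $N_0(t,0)=\mathrm{Id}$. On $[0,l]$ we have $|N_0-\mathrm{Id}|\le e^{1/4}-1<1/3$. So we may define

$$N=N_0\Big(\int\chi N_0\,dx\Big)^{-1},\qquad K(t)=\langle RN,\chi\rangle .$$

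Then $N\in\mathcal X$, $\int\chi N\,dx=\mathrm{Id}$, and $|N^{\pm1}|\le2$ on $[0,l]$. The term of $K$ containing $u_x$ equals

$$\int u\,\partial_x(\chi S'N)\,dx=\int u\,(\chi'S'+\chi uS''+\chi S'S)N\,dx .$$

Estimating this and the other terms directly gives $|K(t)|\le C\rho^3$. Both $N$ and $K$ are holomorphic for $|k|<\rho$.

We claim that

$$N_t=RN-NK. \tag{12}$$

Construct $S^\delta,R^\delta,N^\delta,K^\delta$ from $w^\delta$ and $u^\delta=w^\delta_x$, using the same $\chi$. By (10), $w^\delta$ is absolutely continuous in $t$ with values in $C^j(\bar I)$, for every $j$ and bounded $I$. The same is then true of $N^\delta$. Moreover,

$$E_\delta:=w^\delta_t+u^\delta_{xx}-g(u^\delta)=(g(u))^\delta-g(u^\delta)\to0\quad\text{in }L^1(J\times I),$$

because $u\in L^2(J\times I)$, and $u\in L^3(J\times I)$ when $B\neq0$, for every bounded $I$.

Let $Z=N^\delta_t-R^\delta N^\delta+N^\delta K^\delta$. By (11) and the normalization of $N^\delta$,

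$$Z_x=S^\delta Z+E_\delta S'(w^\delta)N^\delta,\qquad \int\chi Z\,dx=0 .$$

Variation of constants gives

$$Z=N^\delta\Big(\Omega-\int\chi N^\delta\Omega\,dx\Big),\qquad \Omega=\int_0^xE_\delta\,(N^\delta)^{-1}S'(w^\delta)N^\delta\,dx'.$$

Thus $Z\to0$ in $L^1(J\times I)$. For each $t$ we also have $u^\delta\to u$ in $L^2$, and $w^\delta\to w$ and $N^\delta\to N$ in $H^1(I)$. Hence $R^\delta N^\delta\to RN$ in $H^{-1}(I)$ and $K^\delta\to K$. All these quantities are bounded uniformly in $t$ and $\delta$, so (12) follows.

Now solve $\dot\Gamma=K\Gamma$ with $\Gamma(0)=N(0,0)^{-1}$. By (12), $\Phi=N\Gamma$ is an invertible Lax solution. It is holomorphic for $|k|<\rho$.

Conversely, any Lax solution has the form $\phi=N\,m(t)$, where $m=\int\chi\phi\,dx$. Then $\dot m=\langle R\phi,\chi\rangle=Km$, so $\phi=\Phi\,\phi(0,0)$. In particular $\Phi$ does not depend on $\rho$ or $\chi$, and it is entire.

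Finally, $|\Gamma^{\pm1}|\le2e^{C\rho^3}$, and the equation in $x$ gives $|N(t,x)^{\pm1}|\le2e^{C_x\rho}$. Take $\rho=1+|k|$. ∎

For a vector Lax solution $\phi$, call $\psi=e^{w\sigma}\phi$ a *wave function*. It is determined by its value at $(0,0)$, which may be chosen freely. It either vanishes identically or vanishes nowhere. For every $t$ it satisfies

$$\psi_x=(U_0+u\sigma)\psi=\begin{pmatrix}k&u\\v&-k\end{pmatrix}\psi . \tag{13}$$

### 3.2 Spatial decay is preserved

We have no bound on $u^3$ that is uniform in $x$. The next lemma avoids needing one, by using a quantity whose evolution is only quadratic in $u$.

**Lemma 6.** *For a wave function $\psi$, the function $q=B\psi_1^2-\psi_2^2$ satisfies*

$$q_t+q_{xxx}=6uv\,q_x . \tag{14}$$

*If $4Bk^2\ne A^2$, then $|\psi(t,x)|\le C_k|\psi(0,x)|$ on $J\times\mathbb R$, with $C_k$ independent of $t$ and $x$.*

*Proof.* Put $\Xi=8kB\psi_1\psi_2-2A(B\psi_1^2+\psi_2^2)$. Differentiating with (13) gives

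$$\begin{aligned}q_x&=2k(B\psi_1^2+\psi_2^2)-2A\psi_1\psi_2,\\ q_{xx}&=4k^2q+4k(A+2Bu)\psi_1\psi_2-2A(v\psi_1^2+u\psi_2^2),\\ q_{xxx}&=(4k^2+4uv)q_x+u_x\Xi .\end{aligned}$$

Let $Q=\operatorname{diag}(B,-1)$. The matrix $Q\sigma$ is antisymmetric, so $e^{w\sigma}$ preserves the bilinear form given by $Q$. Therefore

$$q=\phi^TQ\phi,\qquad \phi^TQ\sigma\phi=0,\qquad 2\phi^TQS\phi=q_x,\qquad 2\phi^TQS'\phi=2\psi^TQ[U_0,\sigma]\psi=\Xi .$$

It follows that $q_t=2\phi^TQR\phi=(2uv-4k^2)q_x-u_x\Xi$. Adding the formula for $q_{xxx}$ proves (14).

Now fix $k$ with $4Bk^2\neq A^2$, and let $I=(x,x+1)$. We claim that every solution of (13) on $I$, for any potential with $\|u\|_{L^2(I)}\le M$, satisfies

$$c|\psi(x)|^2\le\|q\|_{H^{-3}(I)},\qquad \|q\|_{L^\infty(I)}+\|q_x\|_{L^\infty(I)}\le C|\psi(x)|^2, \tag{15}$$

where $c,C>0$ depend only on $k,A,B,M$. The second bound follows from Gronwall's inequality and the formula for $q_x$.

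Suppose the first bound fails. Translate $I$ to $(0,1)$. There are then potentials $u_j$ and solutions $\psi^{(j)}$ with $|\psi^{(j)}(0)|=1$ and $q_j\to0$ in $H^{-3}(I)$. The $\psi^{(j)}$ are bounded in $H^1(I)$. Along a subsequence they converge uniformly, and the $u_j$ converge weakly in $L^2(I)$. The limit is a nowhere vanishing solution of an equation of the form (13), with $q\equiv0$.

For this limit, $\psi_1$ has no zeros, and $\gamma=\psi_2/\psi_1$ is continuous with $\gamma^2=B$. So $\gamma$ is constant. But (13) implies the Riccati equation

$$\gamma_x=A-2k\gamma+u(B-\gamma^2). \tag{16}$$

Hence $A=2k\gamma$ and $A^2=4Bk^2$, a contradiction. This proves (15).

By (14) and (15), for almost every $t$,

$$\|q_t\|_{H^{-3}(I)}\le C\big(\|q\|_{L^2(I)}+\|uv\|_{L^1(I)}\|q_x\|_{L^\infty(I)}\big)\le C\|q\|_{H^{-3}(I)} .$$

Gronwall's inequality in $t$ and (15) finish the proof. ∎

### 3.3 Asymptotics for large $k$

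Write

$$\kappa=|\operatorname{Re}k|,\qquad \theta=kx-4k^3t,\qquad \mu=\frac A{2k},\qquad \Delta=B-\mu^2 .$$

For large $\kappa$, the number $\Delta$ is bounded. It is also nonzero, since $(A,B)\ne(0,0)$.

**Lemma 7.** *For $\kappa\ge\kappa_0(M,A,B)$ there is a wave function*

$$\psi(t,x;k)=e^{\theta+\lambda}\begin{pmatrix}1\\ \mu+\Delta\zeta\end{pmatrix}$$

*whose value at $(0,0)$ depends only on $k$ and $u(0)$. For fixed $(t,x)$, both $\lambda(t,x;k)$ and $\zeta(t,x;k)$ tend to zero as $\kappa\to\infty$.*

*Proof.* **Step 1: fixed time.** Let $P(\zeta)=1-2\mu\zeta-\Delta\zeta^2$. Let $G=e^{-2kx}\mathbf 1_{x>0}$ if $\operatorname{Re}k>0$, and $G=-e^{-2kx}\mathbf 1_{x<0}$ if $\operatorname{Re}k<0$. Then $G$ is a fundamental solution of $\partial_x+2k$, with $\|G\|_1=1/(2\kappa)$ and $\|G\|_2=1/(2\sqrt\kappa)$.

The convolution of two $L^2$ functions lies in $C_0(\mathbb R)$. For large $\kappa$, the map $\zeta\mapsto G*(u(t)P(\zeta))$ is therefore a contraction of the unit ball of $C_0(\mathbb R)$. Its fixed point satisfies

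$$\zeta_x=-2k\zeta+uP(\zeta),\qquad \|\zeta(t)\|_\infty\le C\kappa^{-1/2},\qquad \|\zeta(t)\|_2\le C\kappa^{-1}. \tag{17}$$

Increase $\kappa_0$ so that $|P(\zeta)-1|\le1/2$.

Put $\gamma=\mu+\Delta\zeta$. Then $B-\gamma^2=\Delta P(\zeta)$, so $\gamma$ solves (16). Consequently

$$\psi^t(x)=\exp\Big(kx+\int_0^xu\gamma\,dx'\Big)\begin{pmatrix}1\\ \gamma\end{pmatrix}$$

solves (13) at time $t$. The integral is $O(|x|^{1/2})$, so $\psi^t\to0$ as $x\operatorname{Re}k\to-\infty$. Wronskians of solutions of (13) are constant. Hence every solution tending to zero at that end is a multiple of $\psi^t$.

**Step 2: evolution.** Let $\psi$ be the wave function with $\psi(0,\cdot)=\psi^0$. By Lemma 6, $\psi(t,\cdot)$ tends to zero at the same end, so it is a nonzero multiple of $\psi^t$. Thus $\psi_1$ never vanishes and $\gamma=\psi_2/\psi_1$. In particular $\gamma,\zeta\in\mathcal X$. We can write $\psi_1=e^{\theta+\lambda}$, where $\lambda$ is continuous, $\lambda(0,0)=0$ and $\lambda_x=u\gamma$.

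**Step 3: the exponent at spatial infinity.** We have $q=\Delta e^L$ with $L=2\theta+2\lambda+\log P(\zeta)$, using the principal logarithm. Since $P'(\zeta)=-2\gamma$, (17) gives

$$\nu:=L_x=2k+\frac{4k\gamma\zeta}{P(\zeta)}\in\mathcal X .$$

Dividing (14) by $q$ gives

$$L_t=-\nu_{xx}-\tfrac32(\nu^2)_x-\nu^3+6uv\,\nu .$$

Test this against $\chi_0(\cdot-y)$, integrate in time from $0$ to $t$, and let $y\to-\infty$ with $k$ fixed. At each time, $\nu\to2k$ at spatial infinity, and the $L^1$ norm of $uv$ over the support of the test function tends to zero. Both quantities are uniformly bounded. By dominated convergence, the right side tends to $-8k^3t$.

On the left, the term $2\theta$ contributes exactly $-8k^3t$, and the contribution of $\log P(\zeta)$ tends to zero. Since $\lambda_x\in L^2(\mathbb R)$ at times $0$ and $t$, averages of $\lambda$ near $y$ may be replaced by values at $y$. We conclude that

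$$\lambda(t,y)-\lambda(0,y)\to0\qquad(y\to-\infty).$$

**Step 4: the size of the exponent.** By Step 3 and $\lambda_x=\mu u+\Delta u\zeta$,

$$\lambda(t,x)-\lambda(0,x)=\lim_{y\to-\infty}\left\{\frac A{2k}\int_y^x\big[u(t)-u(0)\big]dx'+\Delta\int_y^x\big[(u\zeta)(t)-(u\zeta)(0)\big]dx'\right\}.$$

By (17), the second integral converges absolutely and is $O(\kappa^{-1})$. Therefore $A\int_y^x[u(t)-u(0)]\,dx'$ has a finite limit. That limit does not involve $k$, so the first term contributes $O(|k|^{-1})$ for fixed $(t,x)$. Finally, $\lambda(0,x)=\int_0^x(\mu u+\Delta u\zeta)\,dx'=O(\kappa^{-1})$ for fixed $x$. Hence $\lambda(t,x;k)\to0$. ∎

### 3.4 Proof of uniqueness

Direct multiplication gives $(\sigma+\mu)U_0(-k)=U_0(k)(\sigma+\mu)$. Since $\sigma+\mu$ commutes with $\sigma$, the same relation holds with $S$, $S'$ or $R$ in place of $U_0$. So $\sigma+\mu$ maps wave functions for $-k$ to wave functions for $k$.

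Let $\lambda^-,\zeta^-$ be the functions given by Lemma 7 at $-k$. Then

$$\Delta^{-1}(\sigma+\mu)\psi(t,x;-k)=e^{-\theta+\lambda^-}\begin{pmatrix}\zeta^-\\1+\mu\zeta^-\end{pmatrix}$$

is a second wave function for $k$. Let $W$ be the matrix with first column $\psi(t,x;k)$ and this second column. Its value $W(0,0;k)$ depends only on $k$ and $u(0)$. For fixed $(t,x)$,

$$W(t,x;k)=(\mathrm{Id}+o(1))\begin{pmatrix}e^\theta&0\\0&e^{-\theta}\end{pmatrix}\qquad\text{as }|\operatorname{Re}k|\to\infty. \tag{18}$$

Put $\Psi=e^{w\sigma}\,\Phi\,e^{-w(0,0)\sigma}$. By Lemma 5, $W(t,x;k)=\Psi(t,x;k)\,W(0,0;k)$.

Let $\tilde u$ be another weak solution on $J$ with $\tilde u(0)=u(0)$. Take $M$ to bound both solutions, and mark the objects built from $\tilde u$ with tildes. Fix $(t,x)$ and define

$$\mathcal E(k)=\Psi(t,x;k)\,\tilde\Psi(t,x;k)^{-1}.$$

By Lemma 5, $\mathcal E$ is entire and $|\mathcal E(k)|\le\exp(C(1+|k|)^3)$. Since $W(0,0;k)=\tilde W(0,0;k)$, we have $\mathcal E\,\tilde W=W$ at $(t,x)$ for large $|\operatorname{Re}k|$. By (18),

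$$\mathcal E(k)\to\mathrm{Id}\qquad\text{as }|\operatorname{Re}k|\to\infty .$$

In particular, $\mathcal E$ is bounded on the eight rays $\arg k=\pi/8+j\pi/4$, none of which is imaginary. These rays divide the plane into sectors of opening $\pi/4<\pi/3$. The Phragmén–Lindelöf principle, applied to each entry, shows that $\mathcal E$ is bounded in every sector. By Liouville's theorem, $\mathcal E\equiv\mathrm{Id}$.

Thus $\Psi=\tilde\Psi$ on $J\times\mathbb R$. Since $\Psi_x\Psi^{-1}=U_0+u\sigma$, we conclude that $u(t)=\tilde u(t)$ for every $t\in J$. ∎

## 4. Completion of the proofs

**Theorem 1.** Uniqueness was proved in Section 3.

Given $u_0\in L^2$, take $f_\varepsilon=f$. Choose the lattice data so that $u_\varepsilon^-(0)=0$ and $u^+_\varepsilon(0)$ is the step function of cell averages of $u_0$. Proposition 4 gives a global weak solution $u\in L^2_{\rm loc}H^1_{\rm loc}$ with initial value $u_0$. By (5), (7) and weak lower semicontinuity, $\|u(t)\|_2\le\|u_0\|_2$ for all $t\in\mathbb R$.

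Repeat the construction with initial value $u(t_0)$. By uniqueness it produces $u(\cdot+t_0)$. Evaluating at time $-t_0$ gives $\|u_0\|_2\le\|u(t_0)\|_2$. The norm is therefore conserved. Together with weak continuity, this gives $u\in C(\mathbb R;L^2)$. ∎

**Theorem 2.** Global existence was shown in Section 2.1.

For part 1, every subsequential limit in Proposition 4 is a weak solution with initial value $u_0^+$. By Theorem 1 it equals $u^+$, so the whole family converges. The symmetry $(r,p)(\tau)\mapsto(r,-p)(-\tau)$ of (1) exchanges $u_\varepsilon^+$ and $u_\varepsilon^-$, which gives the statement for the other sign.

For part 2, take any sequence $\varepsilon\to0$ and times $t_\varepsilon\to t$ in $[-T,T]$. By part 1,

$$\big(u_\varepsilon^+(t_\varepsilon),\,u_\varepsilon^-(-t_\varepsilon)\big)\rightharpoonup\big(u^+(t),\,u^-(-t)\big)\quad\text{in }L^2\times L^2 .$$

By (5), (7) and strong convergence of the data, the squared norm of the left side tends to $\|u_0^+\|_2^2+\|u_0^-\|_2^2$. By Theorem 1, this is the squared norm of the right side. The convergence is therefore strong. Since $u^\pm\in C(\mathbb R;L^2)$ and $[-T,T]$ is compact, it is uniform in $t$. ∎
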